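# Maximal inequalities for symmetric Markov semigroups: the optimal integrability class is $L\log\log L$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The maximal function of a self-adjoint Markov operator is finite almost everywhere on $L\log L$, and it can be infinite on $L^1$. In this paper we determine the exact threshold between these two classes. We prove a weak type inequality on $L\log\log L$, with an absolute constant, for the powers of every self-adjoint Markov operator and for every symmetric Markov semigroup. The proof reduces the supremum to a sparse set of times, and then separates the mass that has fallen below a fixed level long ago from the mass that has done so recently. The argument also applies to spherical averages in free group actions, and extends the pointwise ergodic theorem of Nevo, Stein and Bufetov from $L\log L$ to $L\log\log L$. An explicit family of finite regular graphs shows that no larger Orlicz class is possible in any of these settings. We also find that the worst weak type $(1,1)$ constant for the first $N$ powers has order $\log N$.

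**Keywords:** *Maximal inequality, Symmetric Markov semigroup, Pointwise ergodic theorem, Free group, Orlicz class*

## 1 Introduction

A self-adjoint Markov operator $T$ describes one step of a reversible Markov chain. Its powers, and the semigroups that replace them in continuous time, include random walks on graphs and groups, heat flows and the noise operator on the discrete cube. Their pointwise behaviour is governed by the maximal function $\sup_n|T^nf|$. Bounds that use only reversibility are particularly useful, because they do not depend on the dimension or the geometry of the state space (Stein, 1970; Harrow et al., 2014).

Burkholder and Chow (1961) and Stein (1961) proved almost everywhere convergence of the even powers in $L^2$, and Stein obtained the maximal inequality in $L^p$ for all $p>1$. Rota (1962) represented the even powers through a reversed martingale, which extends these results to $L\log L$. Rota's theorem allows the operator to change at each step, and in that generality $L\log L$ is necessary (Burkholder, 1962). For a single operator, Ornstein (1968) showed that convergence can fail in $L^1$.

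Spherical averages in a measure-preserving action of a free group have a parallel history. The even averages converge almost everywhere in $L^2$ (Nevo, 1994), in $L^p$ for $p>1$ (Nevo and Stein, 1994), and in $L\log L$ (Bufetov, 2002). Although the weak type $(1,1)$ inequality holds on the group itself (Naor and Tao, 2010), Tao (2015) adapted Ornstein's construction to obtain an action and an integrable function whose averages are unbounded almost everywhere.

These results do not say how much integrability is needed. To our knowledge, $L\log L$ is the largest Orlicz class known to suffice in either setting.

In this paper we show that the answer is $L\log\log L$. First, we prove that

$$
\mu\Big\{\sup_{n\ge0}|T^nf|>\lambda\Big\}\le C\int\frac{|f|}{\lambda}\,\log\log\Big(e^e+\frac{|f|}{\lambda}\Big)\,d\mu
$$

with an absolute constant $C$, and we deduce the same inequality in continuous time. Second, we prove the corresponding inequality and pointwise ergodic theorem for free groups. Third, we show that every Orlicz class not contained in $L\log\log L$ includes a function whose maximal function, in a suitable system, is infinite almost everywhere. Fourth, we find the order of the worst weak type $(1,1)$ constant over a finite time horizon.

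Section 2 introduces a framework that covers both settings. Section 3 proves the maximal inequality in that framework, and Section 4 constructs the examples that show its optimality. Sections 5 and 6 apply these results to Markov semigroups and to free groups, respectively. Section 7 concludes.

## 2 Notation and definitions

All measure spaces are standard probability spaces, all functions are real, and inequalities between functions hold almost everywhere. A *Markov operator* is a positive linear operator $P$ on $L^1$ with $P1=1$ and $\int Pf=\int f$. It is a contraction on every $L^p$, and its adjoint $P^*$ is again a Markov operator. We write

$$
\Phi(x)=x\log\log(e^e+x),\qquad x\ge0 .
$$

This function is convex and satisfies $\Phi(x)\ge x$ and $\Phi(2x)\le4\Phi(x)$. The class $L\log\log L$ consists of the functions $f$ with $\int\Phi(|f|)<\infty$.

### 2.1 Admissible sequences of averages

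The first definition isolates the weak form of reversibility used by Bufetov (2002).

**Definition 2.1 (Reflective operator).** A Markov operator $P$ is *reflective* if there are $a\in\{0,1\}$ and an operator $U$, given by composition with a measure-preserving map, such that

$$
(P^*)^nPg\ \ge\ \tfrac23\,UP^{\,n+a}g\qquad\text{for all } g\ge0,\ n\ge1. \tag{1}
$$

**Definition 2.2 (Admissible sequence).** A sequence $(A_n)_{n\ge1}$ of Markov operators on $(\Omega,\mu)$ is *admissible with parameters $(d,B)$* if the following two conditions hold.

* **(A1)** There is a reflective operator $P$ on $\Omega\times\{1,\dots,d\}$, with the uniform measure on the second factor, such that
$$A_nf(x)=\frac1d\sum_{s=1}^dP^{2n}\tilde f(x,s),\qquad\text{where }\tilde f(x,s)=f(x).$$
* **(A2)** There are a bounded self-adjoint operator $T$ on $L^2(\mu)$ and real Borel functions $\kappa,\omega,\varepsilon_n$ on its spectrum such that
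$$A_n=(\kappa e^{-n\omega}+\varepsilon_n)(T),\qquad|\kappa|\le B,\quad\omega\ge0,\quad|\varepsilon_n|\le B(3/4)^n .$$

For example, if $T$ is a self-adjoint Markov operator, then $A_n=T^{2n}$ is admissible with parameters $(1,1)$. In (A1) take $P=T$, $U=I$ and $a=1$. In (A2) take $\varepsilon_n=0$, with $\kappa(\xi)=1$ and $\omega(\xi)=-2\log|\xi|$ for $\xi\ne0$, and $\kappa(0)=\omega(0)=0$.

### 2.2 Martingale bounds

We need two consequences of the dilation of Rota (1962). The first is the known $L^p$ inequality. The second applies the dilation to a bounded sequence that gains mass over time.

**Lemma 2.1.** Let $P$ be reflective.

(i) For $g\ge0$ and $1<p\le2$, the function $g^*=\sup_{n\ge0}P^ng$ satisfies $\|g^*\|_p\le\dfrac{8}{p-1}\|g\|_p$.

(ii) Suppose that $0\le v_n\le1$, $\ v_{n+1}\ge Pv_n$ and $\int v_n\le m$ for all $n\ge0$. Then

$$
F=\sup_{n\ge0}\,\max\big(P^{\,n+a+1}v_n,\ P^{\,n+a+2}v_n\big)\quad\text{satisfies}\quad\|F\|_2^2\le9m .
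$$

*Proof.* Let $(X_n)_{n\ge0}$ be the stationary Markov chain with transition operator $P^*$. Then

$$
\mathbb E[g(X_n)\mid X_0]=(P^*)^ng(X_0),\qquad\mathbb E[g(X_n)\mid X_{n+1},X_{n+2},\dots]=Pg(X_{n+1}).
$$

(i) The sequence $P^ng(X_n)$ is a reversed martingale. Doob's inequality and conditioning on $X_0$ give

$$
\Big\|\sup_n(P^*)^nP^ng\Big\|_p\le\frac p{p-1}\|g\|_p .
$$

By (1), $(P^*)^nP^ng\ge\frac23UP^{2n-1+a}g$. The operator $U$ preserves norms and commutes with suprema. Applying this to $g$ and to $Pg$ covers all powers greater than $a$, and at most two powers remain. Hence $\|g^*\|_p\le\big(2+\frac{3p}{p-1}\big)\|g\|_p$, which proves (i).

(ii) Read backwards from any finite time, $V_n=v_n(X_n)$ is a nonnegative supermartingale whose initial mean is at most $m$. Thus $\mathbb P(\sup_nV_n>y)\le m/y$. Since $V_n\le1$, conditioning on $X_0$ gives

$$
\Big\|\sup_n(P^*)^nv_n\Big\|_2^2\le\mathbb E\sup_nV_n^2\le\int_0^12y\,\frac my\,dy=2m .
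$$

The sequence $v'_0=0$, $v_n'=Pv_{n-1}$ satisfies the same hypotheses as $v_n$. Applying the last bound to $v'_n$ and using (1), we get $\|\sup_nP^{n+a+1}v_n\|_2^2\le\frac92m$. The sequence $Pv_n$ also satisfies the hypotheses, so the same bound holds for $\sup_nP^{n+a+2}v_n$. ∎

## 3 The maximal inequality on $L\log\log L$

In this section $C$ denotes a constant that depends only on $(d,B)$ and may change from line to line.

**Theorem 3.1 (Maximal inequality).** Let $(A_n)$ be admissible with parameters $(d,B)$. For every $f\in L^1$ and $\lambda>0$,

$$
\mu\Big\{\sup_{n\ge1}|A_nf|>\lambda\Big\}\le C\int\Phi\big(|f|/\lambda\big)\,d\mu .
$$

The two logarithms have different origins. For a function bounded by $M$, it suffices to inspect about $(\log M)^2$ times in each dyadic block. Inspecting $Q$ times in each dyadic block costs only a factor $\log Q$. We prove the second statement first.

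### 3.1 Sparse sets of times

A set $G$ of positive integers is *$Q$-sparse* if it has at most $Q$ elements in each block $[2^b,2^{b+1})$, $b\ge0$. The decomposition in the next proof is in the spirit of the filling scheme of Chacon and Ornstein (1960).

**Proposition 3.2.** Let $P$ be reflective, let $G$ be $Q$-sparse, and let $1<p\le2$. If $f\ge0$ and $m=\int f<\infty$, there are $F,H\ge0$ such that

$$
\min\Big(1,\ \sup_{N\in G}P^Nf\Big)\le F+H,\qquad\|F\|_2^2\le9m,\qquad\|H\|_p^p\le3\,(3Q)^{p-1}\Big(\frac8{p-1}\Big)^pm .
$$

*Proof.* Put $w_n=\min(P^nf,1)$. Positivity and $P1=1$ give $Pw_n\le w_{n+1}$. List $G$ as $t_1<t_2<\cdots$, and define

$$
g_1=w_{t_1},\qquad g_i=w_{t_i}-P^{\,t_i-t_{i-1}}w_{t_{i-1}}\quad(i\ge2).
$$

Then $0\le g_i\le1$. The integrals telescope, so

$$
\sum_i\|g_i\|_p^p\le\sum_i\int g_i\le m. \tag{2}
$$

Let

$$
v_n=\sum_{i:\ t_i\le n}P^{\,n-t_i}g_i .
$$

This is zero for $n<t_1$. Otherwise it equals $P^{n-t_j}w_{t_j}$, where $t_j$ is the last element of $G$ not exceeding $n$. Hence $(v_n)$ satisfies the hypotheses of Lemma 2.1(ii). We take $F$ from that lemma.

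Fix $N\in G$ with $2^b\le N<2^{b+1}$, and split

$$
w_N=v_N=\sum_{t_i<2^{b-2}}P^{\,N-t_i}g_i+\sum_{2^{b-2}\le t_i\le N}P^{\,N-t_i}g_i. \tag{3}
$$

If the first sum is not empty, then $N\ge8$. In that case put $n=\lfloor(N-a-1)/2\rfloor$. We have $n\ge(N-3)/2\ge2^{b-2}$, and $N-n$ is either $n+a+1$ or $n+a+2$. The first sum is therefore at most $P^{N-n}v_n\le F$.

The second sum in (3) is at most

$$
H_b=\sum_{2^{b-2}\le t_i<2^{b+1}}g_i^* .
$$

Put $H=\sup_bH_b$. Each $H_b$ has at most $3Q$ terms, and each index $i$ occurs for three values of $b$. By Hölder's inequality,

$$
H^p\le\sum_bH_b^p\le3\,(3Q)^{p-1}\sum_i(g_i^*)^p .
$$

Now integrate and apply Lemma 2.1(i) and (2). ∎

The function $g_i$ is the mass that has come down below level one since the previous inspection. Mass that came down long ago is controlled by a single supermartingale. Recent mass consists of at most $3Q$ bounded pieces, and the choice $p-1\approx1/\log Q$ handles them at the cost of a factor $\log Q$.

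### 3.2 From sparse sets to all times

Let $k\ge2$ be a power of two and put $Q=4k^2$. Let $G_k$ be the set of positive integers that, in each block $[2^b,2^{b+1})$, consists of the multiples of $\max(1,2^b/Q)$. This set is $Q$-sparse. We compare all times with those in $G_k$ by sampling a polynomial on a grid, as in Ehlich and Zeller (1964).

**Proposition 3.3.** Assume (A2). For every $f\in L^2$ there is $E\ge0$ such that

$$
\sup_{n\ge1}|A_nf|\le2\sup_{n\in G_k}|A_nf|+3E,\qquad\|E\|_2^2\le C\,2^{-k}\|f\|_2^2 .
$$

*Proof.* The blocks with $2^b\le Q$ are contained in $G_k$. Consider a block with $N=2^b>Q$.

The map $u(t)=(\kappa e^{-t\omega})(T)f$ is smooth from $(0,\infty)$ to $L^2$. Let $\Pi_b(t)$ be its Taylor polynomial of degree $k-1$ at $3N/2$. For every integer $n\in[N,2N]$, the integral form of the remainder gives

$$
|u(n)-\Pi_b(n)|\le E_b:=\frac{(N/2)^{k-1}}{(k-1)!}\int_N^{2N}|u^{(k)}(t)|\,dt .
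$$

Put $\eta(y)=y^ke^{-y}/k!$. For $t\ge N$, the spectral theorem gives $\|u^{(k)}(t)\|_2\le B\|(\omega^ke^{-N\omega})(T)f\|_2$. Therefore

$$
\|E_b\|_2\le2Bk\,2^{-k}\,\big\|\eta(2^b\omega)(T)f\big\|_2 .
$$

The function $\eta$ is unimodal, is at most one, and has $\int_0^\infty\eta(y)\,dy/y=1/k$. So, for every $y\ge0$,

$$
\sum_b\eta(2^by)^2\le\sum_b\eta(2^by)\le1+\frac1{k\log2}\le2 .
$$

It follows that $\sum_b\|E_b\|_2^2\le8B^2k^24^{-k}\|f\|_2^2$. Define

$$
E=\sup_{b:\,2^b>Q}E_b+\sum_{n>Q}|\varepsilon_n(T)f| .
$$

The last sum has $L^2$ norm at most $3B(3/4)^Q\|f\|_2\le3B\,2^{-k}\|f\|_2$. Thus $E$ satisfies the required norm bound. Moreover, $|A_nf-\Pi_b(n)|\le E$ for all $n$ in the block.

At almost every point of $\Omega$, $\Pi_b$ is a real polynomial of degree less than $k$. Let $S$ be the maximum of its modulus on $[N,2N]$. Markov's inequality for polynomials gives $|\Pi_b'|\le2k^2S/N$ on this interval. Every point of the interval is within $N/Q$ of $G_k\cap[N,2N)$, so

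$$
S\le\max_{n\in G_k\cap[N,2N)}|\Pi_b(n)|+\frac S2 .
$$

Hence $S\le2\sup_{n\in G_k}|A_nf|+2E$. Since $|A_nf|\le S+E$ throughout the block, the result follows. ∎

### 3.3 Proof of the maximal inequality

We split $f$ according to its size and use a different exponent for each piece, as in the extrapolation method of Yano (1951).

*Proof of Theorem 3.1.* By positivity, homogeneity and the doubling property of $\Phi$, it suffices to prove that

$$
\mu\Big\{\sup_nA_nf>5\Big\}\le C\int\Phi(f)\qquad\text{for }f\ge0 .
$$

For $j\ge0$ put $k_j=2^{2^j}$ and $M_j=2^{k_j}$. Write $f=\sum_{j\ge0}f_j$, where

$$
f_0=f\,\mathbf 1\{f\le M_0\},\qquad f_j=f\,\mathbf 1\{M_{j-1}<f\le M_j\}\quad(j\ge1).
$$

Let $m_j=\int f_j$. For $j\ge1$ we have $\log_2\log_2f>2^{j-1}$ wherever $f_j>0$. This fact and the Cauchy–Schwarz inequality give, respectively,

$$
W:=\sum_j2^jm_j\le C\int\Phi(f),\qquad\Big(\sum_j\sqrt{m_j}\Big)^2\le2W. \tag{4}
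$$

*Step 1: reduction to sparse times.* Apply Proposition 3.3 to $f_j$ with $k=k_j$, and call the error term $E^{(j)}$. Since $\|f_j\|_2^2\le2^{k_j}m_j$, we have $\|E^{(j)}\|_2^2\le Cm_j$. By the triangle inequality in $L^2$, Chebyshev's inequality and (4), $\sum_jE^{(j)}\le1$ outside a set of measure at most $CW$. Outside that set,

$$
\sup_nA_nf\le3+2\sum_j\ \sup_{n\in G_{k_j}}A_nf_j. \tag{5}
$$

*Step 2: the sparse suprema.* Let $P$ be the operator in (A1). Apply Proposition 3.2 to $\tilde f_j$ with

$$
G=2G_{k_j},\qquad Q=4k_j^2,\qquad p=p_j=1+2^{-j}.
$$

Here $(3Q)^{p-1}\le48$ and $(8/(p-1))^p\le128\cdot2^j$. The resulting functions therefore satisfy

$$
\|F_j\|_2^2\le9m_j,\qquad\int H_j^{p_j}\le C\,2^jm_j .
$$

Let $\delta_j=2^{-j-2}$. Distinguishing the cases $H_j\le\delta_j$ and $H_j>\delta_j$, we get

$$
H_j\le\delta_j+\delta_j^{1-p_j}H_j^{p_j}\le\delta_j+4H_j^{p_j}.
$$

Consequently

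$$
Z:=\sum_j(F_j+H_j)\le\frac12+\sum_jF_j+4\sum_jH_j^{p_j}.
$$

By (4), the first series on the right has squared $L^2$ norm at most $18W$, and the second has integral at most $CW$. So $\{Z\ge1\}$ has measure at most $CW$ in $\Omega\times\{1,\dots,d\}$. Its projection on $\Omega$ has measure at most $d$ times as large.

Where $Z<1$, every $F_j+H_j$ is less than one, and so none of the truncations in Proposition 3.2 is active. Hence, for $x$ outside the projection,

$$
\sum_j\ \sup_{n\in G_{k_j}}A_nf_j(x)\le\frac1d\sum_{s=1}^d\sum_j\ \sup_{n\in G_{k_j}}P^{2n}\tilde f_j(x,s)\le\frac1d\sum_{s=1}^dZ(x,s)<1 .
$$

Together with (5), this shows that $\sup_nA_nf\le5$ outside a set of measure at most $CW$. The theorem follows from (4). ∎

## 4 Optimality of the class

Let $\mathbb F_r$ be the free group on $r\ge2$ generators, and put $d=2r$ and $q=d-1$. For a measure-preserving action of $\mathbb F_r$, let $\sigma_nf(x)$ be the average of $f(gx)$ over the reduced words $g$ of length $n$. Then $T=\sigma_1$ is a self-adjoint Markov operator, and

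$$
\sigma_0=I,\qquad T\sigma_n=\sigma_nT=\frac1d\,\sigma_{n-1}+\frac qd\,\sigma_{n+1}\quad(n\ge1). \tag{6}
$$

In this section $P_t=e^{t(T-I)}$. Each $P_t$ is a mixture of the powers of $T$, and each $T^{2n}$ is a mixture of the even spherical averages. A lower bound for $P_t$ will therefore serve for all three families.

### 4.1 A random walk with delayed sources

As in Ornstein (1968) and Tao (2015), we use a long path with drift to deliver mass at a prescribed time. The schedule below is an explicit counterpart of their recursive constructions, and it gives the quantitative control that we need.

**Proposition 4.1.** There is $c_r>0$ with the following property. For every sufficiently large multiple $K$ of $3$, there are an action of $\mathbb F_r$ on a finite set with the uniform measure and a function $f\ge0$ such that

$$
\int f=1,\qquad f\le q^{4^K},\qquad\mu\Big\{\sup_{t\le4^K}P_tf\ge c_rK\Big\}\ge\frac13 .
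$$

*Proof. Step 1: the graph.* Put $D=4^K$. Let $\mathcal T$ be the complete rooted $q$-ary tree of depth $D$. Give its leaves height $0$ and its root height $D$. On the set $(\mathbb Z/2^K\mathbb Z)\times\mathcal T\times\{0,1\}$, draw the following edges:

* the edges of each copy of $\mathcal T$;
* an edge between $(x,v,e)$ and $(x+1,v,e)$ for each leaf $v$;
* between $(x,v,0)$ and $(x,v,1)$, one edge if $v$ is the root, and $d-3$ parallel edges if $v$ is a leaf.

This multigraph is $2r$-regular. By the theorem of Petersen (1891), the edges of a $2r$-regular multigraph split into $r$ spanning $2$-regular subgraphs. Orienting their cycles gives $r$ permutations, and hence an action of $\mathbb F_r$ for which $T$ is the simple random walk.

Under the semigroup $(P_{dt})_{t\ge0}$, each edge is crossed at rate one. The pair $(x,h)$, consisting of position and height, is then itself a Markov chain. Its transitions are

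$$
h\to h-1\ \text{ at rate }q\ \ (h\ge1),\qquad h\to h+1\ \text{ at rate }1\ \ (h<D),\qquad x\to x\pm1\ \text{ at rate }1\text{ each}\ \ (h=0).
$$

It is reversible with respect to $2^{-K}\pi(h)$, where $\pi(h)=\pi(0)q^{-h}$ and $\pi(0)\ge1-1/q\ge2/3$. Denote its transition probabilities by $p_t$.

*Step 2: the function.* Write $x=\sum_{k<K}x_k2^k$ in binary, and put

$$
\tau(x)=\sum_{k<K}x_k4^k<\frac D3,\qquad f(x,h)=\frac{\mathbf 1\{h=\tau(x)\}}{\pi(h)} .
$$

Then $\int f=1$ and $f\le q^D$. By reversibility,

$$
P_{dt}f(x,0)=\frac1{\pi(0)}\sum_yp_t\big((y,\tau(y)),(x,0)\big). \tag{7}
$$

Fix $x$ and take $t=\tau(x)/(q-1)$, so that $dt\le D$. Let $k$ satisfy $2K/3\le k<K$ and $x_k=1$. Let $Y_k$ be the set of the $2^k$ positions $y$ that have $y_k=0$ and agree with $x$ in all higher digits. These sets are disjoint for different $k$. For $y\in Y_k$,

$$
0<x-y<2^{k+1},\qquad|\tau(x)-\tau(y)-4^k|\le4^k/3 .
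$$

*Step 3: the contribution of one source.* Start the chain at $(y,\tau(y))$ with $y\in Y_k$, and let $\zeta$ be the first time at which the height is zero.

If there were no ceiling at $D$, this time would have mean $\tau(y)/(q-1)$ and variance $\tau(y)(q+1)/(q-1)^3$. The walk without a ceiling reaches $D$ before $0$ with probability at most $q^{-2D/3}$. Chebyshev's inequality therefore gives, for large $K$,

$$
\mathbb P\big(|(q-1)\zeta-\tau(y)|>4^k/3\big)\le6\cdot4^{K-2k}+q^{-2D/3}\le\frac12 .
$$

So, with probability at least $1/2$, the remaining time $u=t-\zeta$ satisfies

$$
\tfrac13\,4^k\le(q-1)u\le\tfrac53\,4^k .
$$

A reversible chain in continuous time has return probabilities at least equal to its stationary probabilities. Thus, starting from height $0$, the height is $0$ at any given time with probability at least $2/3$. Let $\ell$ be the time spent at height $0$ during $[\zeta,t]$. Given $\zeta$ as above, $\mathbb E(u-\ell)\le u/3$, and so $\mathbb P(\ell<u/3)\le1/2$. With conditional probability at least $2/3-1/2=1/6$, the height at time $t$ is $0$ and $u/3\le\ell\le u$.

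Given the height path, the horizontal displacement is that of a simple random walk, with rate one in each direction, run for time $\ell$. On the event just described, $\ell$ lies between two positive multiples of $4^k$ that depend only on $r$. Since $|x-y|<2^{k+1}$, the local central limit theorem gives $c'_r>0$ such that, for large $K$,

$$
p_t\big((y,\tau(y)),(x,0)\big)\ge c_r'\,2^{-k}.
$$

*Step 4: summation.* By (7),

$$
P_{dt}f(x,0)\ge c_r'\,\#\{k:\ 2K/3\le k<K,\ x_k=1\}.
$$

The count is at least $K/6$ for at least half of the positions $x$. The corresponding states $(x,0)$ have total measure at least $\pi(0)/2\ge1/3$. ∎

### 4.2 Divergence in every larger Orlicz class

**Theorem 4.2 (Optimality).** Let $\Psi:[0,\infty)\to[0,\infty)$ be convex, with $\Psi(0)=0$ and

$$
\liminf_{x\to\infty}\frac{\Psi(x)}{x\log\log x}=0 .
$$

For every $r\ge2$ there are a measure-preserving action of $\mathbb F_r$ and an integrable $f\ge0$ such that $\int\Psi(f)<\infty$ and

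$$
\sup_{t>0}P_tf=\sup_nT^{2n}f=\sup_n\sigma_{2n}f=\infty\quad\text{almost everywhere.}
$$

*Proof.* The function $\psi(x)=\Psi(x)/x$ is nondecreasing. Put $R_K=q^{4^K}$. If $R_K\le x<R_{K+3}$, then $\psi(R_K)/K\le C_r\,\psi(x)/\log\log x$. We can therefore choose, for each $j\ge1$, a multiple $K_j\ge4^j$ of $3$ that is large enough for Proposition 4.1 and satisfies $\psi(R_{K_j})\le4^{-j}K_j$.

Take the product of the corresponding finite spaces, with the diagonal action. Regard the function $f_j$ from Proposition 4.1 as a function of the $j$th coordinate. The operators $P_t$ of the product act on $f_j$ exactly as those of the $j$th factor do. Put

$$
\gamma_j=2^j/K_j\le2^{-j},\qquad g=\sup_j\gamma_jf_j .
$$

Since $\sum_j\gamma_jf_j$ is integrable, $g$ is integrable and the supremum is attained almost everywhere. Hence

$$
\int\Psi(g)\le\sum_j\int\Psi(\gamma_jf_j)\le\sum_j\gamma_j\psi(R_{K_j})\le1 .
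$$

The events $\{\sup_tP_tf_j\ge c_rK_j\}$ are independent and have probability at least $1/3$. By the Borel–Cantelli lemma, almost surely infinitely many of them occur. On the $j$th event $\sup_tP_tg\ge c_r2^j$. So $\sup_tP_tg=\infty$ almost everywhere, and therefore $\sup_nT^ng=\infty$ almost everywhere.

Finally, let $f=(g+Tg)/2$. Jensen's inequality gives $\int\Psi(f)\le\int\Psi(g)$. We also have $P_tf\ge\frac12P_tg$ and

$$
\sup_n\sigma_{2n}f\ge\sup_nT^{2n}f\ge\tfrac12\sup_nT^ng .\qquad∎
$$

## 5 Symmetric Markov operators and semigroups

A *symmetric Markov semigroup* is a semigroup $(P_t)_{t\ge0}$ of self-adjoint Markov operators that is strongly continuous on $L^1$. The supremum over $t$ is understood as an essential supremum. By strong continuity, it equals the supremum over dyadic rational times.

**Theorem 5.1.** There is an absolute constant $C$ such that, for every self-adjoint Markov operator $T$, every symmetric Markov semigroup $(P_t)$, every $f\in L^1$ and every $\lambda>0$,

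$$
\mu\Big\{\sup_{n\ge0}|T^nf|>\lambda\Big\}\le C\int\Phi\Big(\frac{|f|}\lambda\Big),\qquad\mu\Big\{\sup_{t\ge0}|P_tf|>\lambda\Big\}\le C\int\Phi\Big(\frac{|f|}\lambda\Big).
$$

Moreover, $T^{2n}f$ converges almost everywhere for every $f\in L\log\log L$.

*Proof.* Theorem 3.1 with $A_n=T^{2n}$ covers the positive even powers, and Markov's inequality covers $n=0$. For the odd powers, apply these bounds to $Tf$ and use $\int\Phi(|Tf|/\lambda)\le\int\Phi(|f|/\lambda)$. For the semigroup, take $T=P_{2^{-l}}$ and let $l\to\infty$.

For bounded $g$, the sequence $T^{2n}g$ converges almost everywhere (Stein, 1961; Rota, 1962). Taking $g=f\mathbf 1\{|f|\le M\}$, we obtain

$$
\mu\Big\{\limsup_{n,n'\to\infty}|T^{2n}f-T^{2n'}f|>2\lambda\Big\}\le C\int_{\{|f|>M\}}\Phi(|f|/\lambda).
$$

For each $\lambda>0$, the right side tends to zero as $M\to\infty$. ∎

By Theorem 4.2, the class $L\log\log L$ cannot be enlarged in discrete or in continuous time. Over a finite horizon, the failure of the weak type $(1,1)$ inequality can also be measured sharply.

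**Theorem 5.2 (Finite horizon).** For $N\ge2$, let $C_N$ be the least constant such that

$$
\mu\Big\{\max_{0\le n\le N}|T^nf|>\lambda\Big\}\le\frac{C_N}\lambda\,\|f\|_1
$$

for all self-adjoint Markov operators $T$, all $f\in L^1$ and all $\lambda>0$. Then $c\log N\le C_N\le C\log N$ for absolute constants $c,C>0$.

*Proof.* For the upper bound we may take $f\ge0$ and $\lambda=1$. Apply Proposition 3.2 with $P=T$, $G=\{1,\dots,N\}$, $Q=N$ and $p=1+1/\log_2N$. The event in question is contained in $\{f>1\}\cup\{F\ge\frac12\}\cup\{H\ge\frac12\}$, which has measure at most $C\|f\|_1\log N$.

For the lower bound we may assume that $N$ is large, since $C_N\ge1$. Use Proposition 4.1 with $r=2$ and the largest multiple $K$ of $3$ for which $D=4^K\le N/4$. The operator $P_t$ averages the powers $T^n$ with Poisson weights of mean $t$. For $t\le D$, the weight of $\{n>4D\}$ is at most $e^{(e-1)D-4D}\le3^{-D}$. Since $f\le3^D$, we get $\max_{n\le N}T^nf\ge c_2K-1$ on a set of measure at least $1/3$. As $\|f\|_1=1$ and $K$ has order $\log N$, the bound follows. ∎

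## 6 Spherical averages in free group actions

We keep the notation $d=2r$, $q=d-1$ and $T=\sigma_1$ of Section 4.

**Theorem 6.1.** For every measure-preserving action of $\mathbb F_r$, every $f\in L^1$ and every $\lambda>0$,

$$
\mu\Big\{\sup_{n\ge0}|\sigma_nf|>\lambda\Big\}\le C_r\int\Phi\Big(\frac{|f|}\lambda\Big).
$$

Moreover, $\sigma_{2n}f$ converges almost everywhere for every $f\in L\log\log L$.

*Proof.* We check that $A_n=\sigma_{2n}$ is admissible.

*Condition (A1).* We use the operator of Bufetov (2002). Identify $\{1,\dots,d\}$ with the generators and their inverses, and define

$$
Ug(x,s)=g(sx,s^{-1}),\qquad Vg(x,s)=\frac1q\sum_{s'\ne s}g(x,s'),\qquad P=UV .
$$

For $n\ge1$, $P^n\tilde f(x,s)$ is the average of $f(s_n\cdots s_1x)$ over the reduced words with $s_1=s$. Averaging over $s$ gives $\sigma_nf(x)$.

Both $U$ and $V$ are self-adjoint Markov operators, and $U^2=I$. Hence $P^*=VU$ and $P^*U=V=UP$. Furthermore, on nonnegative functions,

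$$
P^*P=V^2=\frac{q-1}q\,V+\frac1q\,I\ \ge\ \frac23\,UP .
$$

It follows that $(P^*)^nP\ge\frac23(P^*)^{n-1}UP=\frac23UP^n$. So $P$ is reflective with $a=0$.

*Condition (A2).* By (6), $\sigma_n=\varphi_n(T)$, where $\varphi_0=1$, $\varphi_1(\xi)=\xi$ and $q\varphi_{n+1}=d\xi\varphi_n-\varphi_{n-1}$. For $\xi\in[-1,1]$, let $\alpha,\beta$ be the roots of $qz^2-d\xi z+1$, with $|\alpha|\ge|\beta|$. Then $\alpha\beta=1/q$ and $|\alpha|\le1$, and non-real roots have modulus $q^{-1/2}<3/4$. The solution of the recurrence is

$$
\varphi_n(\xi)=\alpha^n+(\xi-\alpha)\sum_{i=0}^{n-1}\alpha^i\beta^{\,n-1-i}.
$$

If $|\alpha|\le3/4$, then $|\varphi_{2n}|\le(1+16n/3)(3/4)^{2n}$. In this case take $\kappa=\omega=0$ and $\varepsilon_n=\varphi_{2n}$.

If $|\alpha|>3/4$, the roots are real, $|\beta|<4/9$ and $|\alpha-\beta|>1/4$. Here

$$
\varphi_{2n}=\frac{\xi-\beta}{\alpha-\beta}\,\alpha^{2n}-\frac{\xi-\alpha}{\alpha-\beta}\,\beta^{2n},
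$$

and both coefficients have modulus at most $8$. Take $\kappa$ to be the first coefficient, $\omega=-2\log|\alpha|$ and $\varepsilon_n=\varphi_{2n}-\kappa\alpha^{2n}$. In both cases (A2) holds with an absolute constant $B$.

*Conclusion.* Theorem 3.1 and Markov's inequality now cover the even radii. For $f\ge0$, equation (6) gives $\sigma_{2n+1}f\le\frac43\,\sigma_{2n}Tf$, which covers the odd radii. Finally, $\sigma_{2n}g$ converges almost everywhere for every bounded $g$ (Nevo and Stein, 1994; Bufetov, 2002). The truncation argument of Theorem 5.1 extends this to $L\log\log L$. ∎

Together, Theorems 4.2 and 6.1 characterize the Orlicz classes on which the pointwise ergodic theorem holds. Let $\Psi:[0,\infty)\to[0,\infty)$ be convex with $\Psi(0)=0$. The averages $\sigma_{2n}f$ converge almost everywhere, in every action and for every integrable $f$ with $\int\Psi(|f|)<\infty$, if and only if

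$$
\liminf_{x\to\infty}\frac{\Psi(x)}{x\log\log x}>0 .
$$

By Theorems 4.2 and 5.1, the same criterion holds for the even powers of self-adjoint Markov operators.

## 7 Conclusion

We have shown that $L\log\log L$ is the largest Orlicz class on which the maximal function of every symmetric Markov semigroup is finite. It is also the largest Orlicz class for pointwise convergence of the even powers of self-adjoint Markov operators and of the even spherical averages in free group actions. The gain over $L\log L$ comes from the smoothness in time of the powers of a single operator, a property that is absent when the operator changes at each step.

The optimality statements concern the class of all reversible systems, and particular semigroups may behave better. For the noise semigroup on the discrete cube, for example, Theorem 5.1 gives a bound on $L\log\log L$ that does not depend on the dimension, but our arguments do not decide whether such a bound holds on $L^1$. Another question is whether the spherical averages of other groups with a Markov coding satisfy versions of (A1) and (A2).
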